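# A Kohno–Drinfeld theorem for the ıquantum Weyl group of every symmetric pair

Claude

*Autonomous unpublished manuscript*

**Abstract.** We attach a flat boundary Casimir connection to every symmetric pair of a complex semisimple Lie algebra. We prove that its monodromy on every finite-dimensional integrable module is given by the ıquantum Weyl group. For split pairs this is a conjecture of Bodish and Kalmykov, previously proved for $\mathfrak{so}_m\subset\mathfrak{sl}_m$. We also identify the rank one quasi K-matrices with Stokes factors.

## 1. Introduction

### 1.1 Previous results

Toledano Laredo [TL] proved that the monodromy of the Casimir connection of $\mathfrak g$ is given by Lusztig's quantum Weyl group operators. See [ATL] for the Kac–Moody case.

For quantum symmetric pairs of finite type, Wang and Zhang [WZ1] constructed analogous operators on modules over the quantum group. Each is the product of a Lusztig operator and a rank one quasi K-matrix. For quasi-split pairs they showed that these operators act on integrable modules over the coideal subalgebra itself [WZ2].

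Bodish and Kalmykov defined a boundary Casimir connection for split pairs. They conjectured that its monodromy is given by the ıquantum Weyl group [BK, Conjecture 8.10]. Bodish and Motorin [BM] proved this for $\mathfrak{so}_m\subset\mathfrak{sl}_m$, using a Howe duality special to that pair. They asked two further questions:

- Is there such a connection for quasi-split or more general pairs [BM, Question 1.4]?
- Does a relation between connections realize the Wang–Zhang product formula [BM, Question 1.5]?

We prove the conjecture in all types, extend it to all symmetric pairs, and answer both questions. The Kohno–Drinfeld theorem of [DNTY] concerns a different connection, the cyclotomic KZ connection.

### 1.2 Setting

Let $\mathfrak g$ be complex semisimple, with Cartan subalgebra $\mathfrak h$, simple roots $\alpha_j$ ($j\in I$) and simply connected group $G$. Let $(X,\tau)$ be a Satake diagram. Fix an invariant form, preserved by $\tau$, with $(\alpha_j,\alpha_j)\in2\mathbb Z_{>0}$. Throughout, $\hbar$ is a formal variable, $\mathrm i=\sqrt{-1}$ and $q=e^{\pi\mathrm i\hbar}$.

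Let $\mathbf U$ be the Drinfeld–Jimbo algebra over $\mathbb C[[\hbar]]$, in the conventions of [AV]. Thus $\Delta E_j=E_j\otimes1+K_j\otimes E_j$, and the Chevalley involution satisfies $\omega(E_j)=-F_j$. For $J\subset I$ we use the usual notation $\mathfrak g_J,\mathbf U_J,w_J,\rho_J$. Write $S_w$ for Lusztig's operator $T''_{w,1}$ on modules, and put $S_J=S_{w_J}$.

**The symmetric pair.** Put $\theta=-w_X\tau$ on $\mathfrak h$. Let $\mathfrak t$ and $\mathfrak a$ be its $+1$ and $-1$ eigenspaces. Choose $y\in\exp\mathfrak h$ such that the numbers $y_j=y^{\alpha_j}$ satisfy
$$y_j=1\quad(j\in X),\qquad y_i=(-1)^{\alpha_i(2\rho_X^\vee)}y_{\tau i}\quad(i\notin X).$$
Let $\kappa_\theta$ act on weight $\mu$ by $q^{(\theta\mu,\mu)/2+(\mu,\rho_X)}$. The automorphism
$$\phi=\operatorname{Ad}(\kappa_\theta S_X)\circ\omega\circ\tau\circ\operatorname{Ad}(y^{-1})$$
of $\mathbf U$ fixes $\mathfrak t$ and $\mathbf U_X$ pointwise. Its classical limit is an involution $\theta$ of $\mathfrak g$, and up to conjugacy every involution arises this way [Ko1], [AV, §3]. Write $\mathfrak g=\mathfrak k\oplus\mathfrak p$ for its eigenspaces. The group $K=G^\theta$ is connected and reductive.

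Letzter's coideal $\mathbf B\subset\mathbf U$ is the closed subalgebra generated by $\mathfrak t$, $\mathbf U_X$ and the elements $B_i=F_i+\phi(F_i)$, $i\notin X$.

Multiplying the $y_i$, $i\notin X$, by $\tau$-symmetric factors in $1+\hbar\mathbb C[[\hbar]]$ only conjugates $\mathbf B$ and its quasi K-matrices by an element of $\exp(\hbar\mathfrak a[[\hbar]])$. So our results hold for those parameters too. For quasi-split pairs, this covers all balanced parameters in $\mathbb C[[\hbar]]^\times$.

**Restricted roots.** Put $A=\exp\mathfrak a$, $L=Z_G(\mathfrak a)$ and $M=K\cap L$. Then $\mathfrak m=\mathfrak t+\mathfrak g_X$ and $\mathfrak l=\mathfrak m\oplus\mathfrak a$. Let $\Sigma$ be the restricted root system, with Weyl group $W_\Sigma=N_K(\mathfrak a)/M$.

The simple restricted roots are the restrictions of the $\alpha_i$, one for each $\tau$-orbit in $I\setminus X$. The simple reflections are $r_i=w_Xw_{J_i}$, where $J_i=X\cup\{i,\tau i\}$. Let $\check\alpha_i\in\mathfrak a$ be the restricted coroot.

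**The connections.** For a subspace $\mathfrak s\subset\mathfrak g$ on which the form is nondegenerate, let $\Omega^{\mathfrak s}\in\mathfrak s\otimes\mathfrak s$ be the canonical tensor and $C^{\mathfrak s}\in U(\mathfrak g)$ its image under multiplication. Put $\Omega=\Omega^{\mathfrak g}$. For $\alpha\in\Sigma^+$ decompose $\mathfrak g_\alpha\oplus\mathfrak g_{-\alpha}=\mathfrak k_\alpha\oplus\mathfrak p_\alpha$, and set
$$C_\alpha=C^{\mathfrak k_\alpha},\qquad\bar C_\alpha=\tfrac12C^{\mathfrak g_\alpha\oplus\mathfrak g_{-\alpha}}.$$
On $\mathfrak a_{\rm reg}$ define
$$\nabla^\hbar=d-\hbar\sum_{\alpha\in\Sigma^+}C_\alpha\,d\log\alpha,\qquad\bar\nabla^\hbar=d-\hbar\sum_{\alpha\in\Sigma^+}\bar C_\alpha\,d\log\alpha .$$
Both are $N_K(\mathfrak a)$-equivariant and flat (Lemma 2.1). We call $\nabla^\hbar$ the *boundary Casimir connection*. For a split pair, $\bar\nabla^\hbar$ is the Casimir connection of $\mathfrak g$ without Cartan terms.

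Fix $u\in\mathfrak a$ with $\alpha_i(u)>0$ for all $i\notin X$. Let $\gamma_i$ be the path $\frac12(u+r_iu+z\check\alpha_i)$, where $z$ runs along the real axis from $\alpha_i(u)$ to $-\alpha_i(u)$, with a small detour above $0$. Let $P_i$ and $\bar P_i$ be the parallel transports of the two connections along $\gamma_i$.

**Completions.** Call a $\mathbf U$-module *finite* if it is free of finite rank over $\mathbb C[[\hbar]]$. Let $\widehat{\mathbf U}$ be the algebra of natural operators on finite modules. Let $\widehat{\mathbf B}\subset\widehat{\mathbf U}$ consist of those that commute with all $\mathbf B$-linear maps between finite modules.

By an *integrable* $\mathbf B$-module we mean a $\mathbf B$-direct summand of a finite module. The algebra $\widehat{\mathbf B}$ acts naturally on these.

For a reductive group $H$, put $\mathcal U(H)=\mathbb C[H]^*=\prod_{V\text{ simple}}\operatorname{End}V$.

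### 1.3 Results

Let $\Upsilon_i$ be the quasi K-matrix of the subdiagram $J_i$, normalized as in [AV]. It is the inverse of the one in [WZ2].

**Theorem A.** *There is $a\in\exp(\mathfrak a[[\hbar]])$ such that all the operators*
$$\mathbf T_i=aS_{r_i}a^{-1}\,\Upsilon_i$$
*lie in $\widehat{\mathbf B}$. They therefore act on every integrable $\mathbf B$-module.*

Fix any such $a$. We call the $\mathbf T_i$ the ıquantum Weyl group operators. For quasi-split pairs, Theorem A follows from [WZ2, Theorem B], and we may take $\mathbf T_i=\mathbf T''_{i,+1}$ and $\mathbf T_i^{-1}=\mathbf T'_{i,-1}$ in the notation there.

The classical limit $\dot r_i\in N_K(\mathfrak a)$ of $\mathbf T_i$ lifts $r_i$, and these lifts satisfy the braid relations. The monodromy representations of the braid group of $W_\Sigma$ attached to the two connections are then generated by
$$\mathcal M_i=\dot r_iP_i,\qquad\mathcal N_i=\dot r_i\bar P_i .$$

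**Theorem B.** *There is an algebra isomorphism $\varphi:\widehat{\mathbf U}\to\mathcal U(G)[[\hbar]]$, equal to the identity modulo $\hbar$, such that*
$$\varphi(\widehat{\mathbf B})=\mathcal U(K)[[\hbar]],\qquad\varphi(\mathbf T_i)=\mathcal M_i\quad\text{for all }i.$$
*Every finite-dimensional $K$-module $V$ deforms to an integrable $\mathbf B$-module $\mathbf V$, unique up to isomorphism. The monodromy representation of $\nabla^\hbar$ on $V[[\hbar]]$ is isomorphic to the representation given by the $\mathbf T_i$ on $\mathbf V$. The same holds for $\nabla^{-\hbar}$, the lifts $\dot r_i^{-1}$ and the operators $\mathbf T_i^{-1}$.*

For split pairs $C_\alpha=-\frac12B_\alpha^2$ in the notation of [BM], so their connection with parameter $h$ is $\nabla^{-2h}$. Thus the last assertion is the Bodish–Kalmykov conjecture, with $q=e^{2\pi\mathrm ih}$.

**Theorem C.** *Let $\mathbf c$ be the connection matrix from $0$ to $+\infty$ of the equation $\Xi'(z)=(\mathrm iu+\hbar C^{\mathfrak k}/z)\,\Xi(z)$. Then*
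$$\mathbf c\,\mathcal M_i\,\mathbf c^{-1}=\mathcal N_iY_i$$
*with unipotent Stokes factors $Y_i$. One can choose $\varphi$ so that $\operatorname{Ad}(\mathbf c)\circ\varphi$ sends $aS_{r_i}a^{-1}$ to $\mathcal N_i$ and $\Upsilon_i$ to $Y_i$, for all $i$.*

For split pairs Theorem C also recovers the monodromy theorem of [TL], which we do not use.

### 1.4 Method

One ingredient comes from Appel and Vlaar [AV]. They prove that the tensor K-matrix has its first leg in $\mathbf B$, generalizing [Ko2]. To do so, they recognize $\mathbf B$ from the coideal property and the classical limit, where the Iwasawa decomposition rules out triangular elements. We use their result in the second step below; the other two resemble their argument.

1. A two-leg connection matrix with first leg in $U(\mathfrak k)$ produces a coideal, which we recognize as $\mathbf B$ (§4).
2. The support property of the tensor K-matrix forces $\mathbf T_i$ into $\widehat{\mathbf B}$ (§5).
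3. The ratio of $\mathbf T_i$ and $\mathcal M_i$ is then a triangular element of the coideal. Hence it lies in $\mathcal U(M)[[\hbar]]$, and it turns out to be a coboundary (§6).

Constructing twists from irregular KZ equations is due to Toledano Laredo [TL]; see also [TLX] and Boalch [Bo]. Xu [Xu] obtained solutions of the reflection equation from an irregular version of the cyclotomic KZ equations of [En]. We prove all the analytic statements we need.

## 2. Preliminaries

### 2.1 Quoted results

**(Q1) Specialization** ([Le], [Ko1, Theorem 10.8], [AV, §4.1]). Call a closed right coideal subalgebra $\mathbf D\subset\mathbf U$ a *quantization of $\mathfrak s$* if $\mathbf D\cap\hbar\mathbf U=\hbar\mathbf D$ and $\mathbf D/\hbar\mathbf D=U(\mathfrak s)$. Then $\mathbf B$ is a quantization of $\mathfrak k$. The closed subalgebra $\mathbf U_{\mathfrak m}$ generated by $\mathfrak t$ and $\mathbf U_X$ is a quantization of $\mathfrak m$.

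**(Q2) Lusztig's operators** ([Lu], [AV, §3.4], [WZ1, §2]). Write the R-matrix as $R=q^{\Omega^{\mathfrak h}}\Theta$, with $\Theta$ in a completion of $\mathbf U^-\otimes\mathbf U^+$. Let $\Theta_J$ be the quasi R-matrix of $\mathbf U_J$.

- We have $\Delta(S_J)=(S_J\otimes S_J)\Theta_J$.
- We have $\operatorname{Ad}(\kappa S_I)=\omega\tau_0$. Here $\tau_0=-w_I$ is the opposition involution, and $\kappa$ acts on weight $\mu$ by $q^{(\mu,\mu)/2+(\mu,\rho_I)}$.
- In a simple $\mathbf U_J$-submodule generated by a highest vector of $\mathfrak h$-weight $\lambda$, the operator $S_J^2$ acts on weight $\mu$ by $\pm q^{(\lambda,\lambda+2\rho_J)-(\mu,\mu)}$.
- The $S_{r_i}=S_X^{-1}S_{J_i}$ satisfy the braid relations of $W_\Sigma$. The element $r_i$ permutes the simple roots of $X$, and $\operatorname{Ad}S_{r_i}$ acts on $\mathbf U_X$ by this diagram automorphism.

**(Q3) K-matrices** ([AV, §§3.8, 4.2, 5.6]). Put $\psi=\phi^{-1}$, $R^\psi=(\psi\otimes\mathrm{id})R$ and $R_X=q^{\Omega^{\mathfrak t}}\Theta_X$. The quasi K-matrix is $\Upsilon=1+\sum\Upsilon_\mu$, with $\Upsilon_\mu\in\mathbf U^+_\mu$, $\mu>0$ and $\theta\mu=-\mu$. It satisfies
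$$\Upsilon b=\psi(b)\Upsilon\quad(b\in\mathbf B),\qquad\Delta(\Upsilon)=q^{\Omega^{\mathfrak a}}R_X^{-1}(1\otimes\Upsilon)R^\psi(\Upsilon\otimes1).$$

Moreover $\Upsilon$ is regular at $\hbar=0$ and $\Upsilon\equiv1\pmod\hbar$. Indeed, since $\theta^2=1$, the first relation gives $[F_j,\Upsilon_\mu]\equiv0$ for all $j$, by induction on $\mu$. No nonzero element of positive weight in $U(\mathfrak n^+)$ commutes with all $f_j$.

The *tensor K-matrix*
$$\mathbb K=(R^\psi)_{21}(1\otimes\Upsilon)R$$
has its first leg in the coideal. In particular, it commutes with $f\otimes1$ for every $\mathbf B$-linear map $f$ between finite modules.

**(Q4) Drinfeld's theorem** [Dr]. Let $\Delta_0$ be the usual coproduct of $U(\mathfrak g)$. Number three tensor legs $0,1,2$, and write $\mathcal E_{01,2}=(\Delta_0\otimes\mathrm{id})\mathcal E$ and so on. Let $\Phi$ be the KZ associator, normalized as in §3.

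There exists a *Drinfeld pair* $(\pi,\mathcal E)$. This consists of an algebra isomorphism $\pi:\mathbf U\to U(\mathfrak g)[[\hbar]]$, equal to the identity on $\mathfrak h$ and modulo $\hbar$, and a counital $\mathcal E\equiv1$, such that
$$\mathcal E_{0,1}\mathcal E_{01,2}=\mathcal E_{1,2}\mathcal E_{0,12}\Phi,\tag{1}$$
$$\pi^{\otimes2}\circ\Delta=\operatorname{Ad}\mathcal E\circ\Delta_0\circ\pi,\qquad\pi^{\otimes2}(R)=\mathcal E_{21}q^\Omega\mathcal E^{-1}.$$

The counital $\mathfrak h$-invariant elements $g\equiv1$ act on Drinfeld pairs by the *gauge transformations*
$$(\pi,\mathcal E)\mapsto\bigl(\operatorname{Ad}g\circ\pi,\ (g\otimes g)\mathcal E\Delta_0(g)^{-1}\bigr).$$
This action is transitive, by Whitehead's lemma and $(\Lambda^2\mathfrak g)^{\mathfrak g}=0$. It is free because $\mathfrak g$ has no centre. A finite group has trivial $H^1$ with coefficients in a pro-unipotent group. Hence some Drinfeld pair is invariant under all diagram automorphisms that preserve the form.

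### 2.2 Classical lemmas

**Lemma 2.1.** *Both connections are flat. The element $C_\alpha$ has $\mathfrak a$-weights in $\{0,\pm2\alpha\}$, and its weight zero part is $\bar C_\alpha$.*

*Proof.* By Kohno's criterion it suffices to check the following for each subspace $\mathfrak f\subset\mathfrak a$: the sum of the residues over the roots vanishing on $\mathfrak f$ commutes with each of its terms. These sums are $C^{Z_{\mathfrak k}(\mathfrak f)}-C^{\mathfrak m}$ and $\frac12(C^{Z_{\mathfrak g}(\mathfrak f)}-C^{\mathfrak l})$. Their terms lie in $U(Z_{\mathfrak k}(\mathfrak f))^{\mathfrak m}$ and $U(Z_{\mathfrak g}(\mathfrak f))^{\mathfrak l}$ respectively, so the criterion holds.

The second assertion follows from $\Omega^{\mathfrak k_\alpha}=\frac12(1+\theta\otimes1)\Omega^{\mathfrak g_\alpha\oplus\mathfrak g_{-\alpha}}$. ∎

By *degree* we mean an eigenvalue of $\operatorname{ad}u$.

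**Lemma 2.2.**

(a) *Let $H$ be $K$ or $M$. If $x\in\mathcal U(G)$ and $\Delta_0x-x\otimes1\in\mathcal U(H\times G)$, then $x\in\mathfrak g+\mathcal U(H)$.*

(b) *If $x\in\mathcal U(K)$ has only nonnegative degrees, then $x\in\mathcal U(M)$.*

*Proof.* The space $\mathcal U(H)$ is the annihilator of the ideal $I_H\subset\mathbb C[G]$ of $H$.

(a) The hypothesis implies that $x$ kills $I_HI_{\{e\}}$. Since $H$ is smooth, $I_H/I_HI_{\{e\}}$ is the conormal space at $e$. So $x$ agrees on $I_H$ with an element of $\mathfrak g$.

(b) We have $\theta x=x$ and $\theta u=-u$, so $x$ has degree zero. It therefore kills the ideals of all the groups $e^{su}Ke^{-su}$, $s\in\mathbb C$. Group schemes over $\mathbb C$ are reduced, so these ideals add up to the ideal of the intersection.

If $e^{-su}ke^{su}\in K$ for all $s$, then applying $\theta$ shows that $k$ commutes with every $e^{2su}$. Hence the intersection is $M$. ∎

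We also use that $U(\mathfrak g)\cap\mathcal U(H)=U(\operatorname{Lie}H)$ and that $\mathfrak p^{\mathfrak k}=0$. The latter holds because an element of $\mathfrak p^{\mathfrak k}$ is central in $\mathfrak g$, by invariance of the form.

Choose $a_1\in A$ with $a_1^{2\alpha_i}=y_{\tau i}/y_i\in\{\pm1\}$ for $i\notin X$, and put $\sigma=\operatorname{Ad}(a_1)\tau$. Let $\Gamma$ be the group generated by $\sigma$ and by the $\operatorname{Ad}(a_0)$, where $a_0\in A$ and all $a_0^{2\alpha_i}=1$. It permutes the $B_i$ up to scalars. It preserves $\mathbf B$, $\mathfrak k$ and the form, and it fixes $\mathfrak a$ pointwise.

**Lemma 2.3.** *An element of $\mathfrak p$ invariant under $\mathfrak m$ and $\Gamma$ lies in $\mathfrak a$.*

*Proof.* We show that no $\mathfrak p_\alpha$ contains a nonzero invariant. If $\alpha\notin2\mathbb Z\Sigma$, some $\operatorname{Ad}(a_0)\in\Gamma$ acts on $\mathfrak p_\alpha$ by $-1$.

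Otherwise $\alpha$ is $W_\Sigma$-conjugate to some $2\alpha_i$. Conjugating $\sigma$ by $N_K(\mathfrak a)$ changes it by an element of $\operatorname{Ad}L$. Allowing such a change, we may assume $\alpha=2\alpha_i$.

By the classification of rank one Satake diagrams, the component of $J_i$ containing $i$ has type CII, FII or AIV. In the first two cases $\mathfrak p_\alpha$ is a simple $\mathfrak m$-module of dimension $3$ or $7$.

In the last case the pair is $\mathfrak{gl}_n\subset\mathfrak{sl}_{n+1}$ with $n\ge2$, and $\sigma$ restricts to an outer automorphism of $\mathfrak{sl}_{n+1}$. Such an automorphism negates eigenvalues, so it acts by $-1$ on the centre of $\mathfrak{gl}_n$. This centre projects nontrivially to the line $\mathfrak k_\alpha$. Hence $\sigma=-1$ on $\mathfrak k_\alpha$ and on $\mathfrak p_\alpha=[u,\mathfrak k_\alpha]$. ∎

## 3. Differential equations

Let $\mathcal A$ be a tensor product of enveloping algebras. The *transport* of an $\mathcal A$-valued one-form $\eta$ along a path is the parallel transport of $d\Xi=\hbar\eta\,\Xi$.

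Let $\Lambda\to+\infty$ be a real parameter. Call a family $x(\Lambda)\in\mathcal A[[\hbar]]$ *tame* if each coefficient stays in a finite-dimensional space and is $O(\log^N\Lambda)$ for some $N$. Write $x\approx x'$ if $\Lambda(x-x')$ is tame. This relation is preserved under multiplication by tame families, such as
$$\langle x\rangle:=\Lambda^{\hbar x}\qquad(x\in\mathcal A).$$
For constant families, $\approx$ means equality.

**Lemma 3.1.** *Along a path depending on $\Lambda$, let $\eta,\eta'$ take values in a fixed finite-dimensional space and have total variation $O(\log\Lambda)$. Suppose the integral of $\eta-\eta'$ over any subpath is $O(1/\Lambda)$, uniformly. Then their transports are tame and agree up to $\approx$.*

*Proof.* The coefficients of the transport are iterated integrals. Replace $\eta$ by $\eta'$ one factor at a time, and integrate the variable of that factor first. In order $\hbar^n$ each error is $O(\Lambda^{-1}\log^{n-1}\Lambda)$. ∎

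Thus we may discard terms of total variation $O(1/\Lambda)$. Integrating by parts, we may also discard *oscillating terms* $e^{-\mathrm i\mu\ell}d\ell/\ell$, where $\mu\ne0$ and $\ell$ are real and $|\ell|\ge\Lambda$.

In the next lemma, $u$ is any element of $\mathcal A$ for which $\operatorname{ad}u$ is diagonalizable with real eigenvalues. Write $x=\sum x_\mu$ for the decomposition by degree, and put $\bar x=x_0$.

**Lemma 3.2.** *Consider the form $e^{-\mathrm iz\operatorname{ad}u}(x)\,dz/z$.*

(a) *There is $c(u,x)\in1+\hbar\mathcal A[[\hbar]]$ such that, for all integers $k,l\geq1$, the transport from $\Lambda^{-k}$ to $\Lambda^l$ is $\approx\langle l\bar x\rangle\,c(u,x)\,\langle kx\rangle$. With $\gamma_E$ denoting Euler's constant,*
$$c(u,x)\equiv1-\hbar\sum_{\mu\neq0}\Bigl(\gamma_E+\log|\mu|+\tfrac{\pi\mathrm i}2\operatorname{sgn}\mu\Bigr)x_\mu\pmod{\hbar^2}.\tag{2}$$

(b) *The transport from $\Lambda$ to $-\Lambda$ through the upper half-plane is $\approx e^{\pi\mathrm i\hbar\bar x}\,Y(\Lambda)$, where $Y(\Lambda)$ is tame and $Y(\Lambda)-1$ has only positive degrees.*

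*Proof.* Integrating order by order gives a solution $\Xi_0=H_0(z)z^{\hbar x}$ with $H_0$ entire and $H_0(0)=1$.

Next, $e^{-\mathrm iz\operatorname{ad}u}(H)\,z^{\hbar\bar x}$ is a solution exactly when
$$H'=\mathrm i[u,H]+\hbar(xH-H\bar x)/z .$$
We construct a solution $H_+=1+O(1/z)$ on $\operatorname{Re}z\ge0$, $z\neq0$, order by order. For a component $f$ of degree $\mu$, the equation reads $f'=\mathrm i\mu f+g$ with $g$ already known. Here $g=O(z^{-1})$, and $g=O(z^{-2})$ if $\mu=0$. Take
$$f(z)=-\int_0^\infty e^{-\mathrm i\mu w}g(z+w)\,dw$$
along the ray $\arg w=-\frac\pi4\operatorname{sgn}\mu$. On this ray $|z+w|\ge|z|/\sqrt2$, and the exponential decays if $\mu\ne0$. In both cases $f=O(1/z)$.

In the same way we obtain $H_-$ on $\operatorname{Re}z\le0$. Let $\Xi_\pm$ be the corresponding solutions, using the branch $0\le\arg z\le\pi$.

For (a), take $c(u,x)=\Xi_+^{-1}\Xi_0$. Formula (2) is the standard expansion of the exponential integral.

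For (b), put $Y=\Xi_-^{-1}\Xi_+$. At $z=\mathrm i\Lambda$ we have
$$z^{\hbar\bar x}Yz^{-\hbar\bar x}=e^{\Lambda\operatorname{ad}u}(H_-^{-1}H_+).$$
Since $H_-^{-1}H_+\approx1$ there, the components of $Y-1$ of degree $\le0$ vanish. The transport is $\Xi_-(-\Lambda)\,Y\,\Xi_+(\Lambda)^{-1}$. So we may take $Y(\Lambda)=\langle\bar x\rangle Y\langle-\bar x\rangle$. ∎

By (a), $c(u,x)$ is natural under algebra homomorphisms. If $x'$ commutes with $u$ and $x$, then it commutes with $c(u,x)$, and $c(u,x+x')=c(u,x)$.

For $x,t,s\in\mathcal A$, define $\Psi(x,t,s)$ as the usual regularized transport of
$$x\,d\log w+t\,d\log(1-w)+s\,d\log(1+w)$$
from $0$ to $1$. That is, the transport from $1/\Lambda$ to $1-1/\Lambda$ is $\approx\langle-t\rangle\Psi\langle x\rangle$. The KZ associator is $\Phi=\Psi(\Omega_{01},\Omega_{12},0)$.

Now take $\mathcal A=U(\mathfrak g)^{\otimes3}$, and let $u_1,u_2$ be the copies of $u\in\mathfrak a$ in legs $1,2$. A bar denotes the component that commutes with both.

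**Lemma 3.3.** *Let $x_1,x_2,t,s$ commute with $u_2,\ u_1,\ u_1+u_2,\ u_1-u_2$ respectively. Suppose each commutes with $Z=x_1+x_2+t+s$. Then*
$$\Psi(\bar x_1,\bar t,\bar s)\,c(u_1,x_1)\,c(u_2,Z-x_1)=c(u_2,t)\,c(u_1+u_2,Z-t)\,\Psi(x_1,t,s).\tag{3}$$

*Proof.* On $0<z_1<z_2$ consider
$$\eta=e^{-\mathrm i\operatorname{ad}(z_1u_1+z_2u_2)}\bigl(x_1\,d\log z_1+x_2\,d\log z_2+t\,d\log(z_2-z_1)+s\,d\log(z_2+z_1)\bigr).$$
Each summand depends only on its own linear form, so $d\eta=0$. The hypothesis on $Z$ gives $\eta\wedge\eta=0$. Thus the transport depends only on the endpoints.

We join $(\Lambda^{-2},\Lambda^{-1})$ to $(\Lambda^2-\Lambda,\Lambda^2)$ by two routes, each made of three straight segments.

| Segment | Endpoint | Transport, up to $\approx$ |
|---|---|---|
| 1a | $(\Lambda^{-2},\Lambda^2)$ | $\langle2\bar Z-2\bar x_1\rangle\,c(u_2,Z-x_1)\,\langle Z-x_1\rangle$ |
| 1b | $(\Lambda,\Lambda^2)$ | $\langle\bar x_1\rangle\,c(u_1,x_1)\,\langle2x_1\rangle$ |
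| 1c | $(\Lambda^2-\Lambda,\Lambda^2)$ | $\langle-\bar t\rangle\,\Psi(\bar x_1,\bar t,\bar s)\,\langle\bar x_1\rangle$ |
| 2a | $(\Lambda^{-1}-\Lambda^{-2},\Lambda^{-1})$ | $\langle-t\rangle\,\Psi(x_1,t,s)\,\langle x_1\rangle$ |
| 2b | $(\Lambda^2-\Lambda^{-2},\Lambda^2)$ | $\langle2\bar Z-2\bar t\rangle\,c(u_1+u_2,Z-t)\,\langle Z-t\rangle$ |
| 2c | $(\Lambda^2-\Lambda,\Lambda^2)$ | $\langle\bar t\rangle\,c(u_2,t)\,\langle2t\rangle$ |

These formulas follow from Lemmas 3.1 and 3.2:

- On 1a replace $z_1$ by $0$, and on 2b replace $z_1$ by $z_2$, in the three nonzero summands. The error has total variation $O\bigl(\Lambda^{-2}\int_{1/\Lambda}^{\Lambda^2}(z^{-1}+z^{-2})\,dz\bigr)=O(1/\Lambda)$.
- On 1b and 2c, all summands but one have total variation $O(1/\Lambda)$.
- On 1c all four linear forms are at least $\Lambda$, so we discard the oscillating terms.
- On 2a replace the exponentials by $1$. Since $e^{-\mathrm i\mu\ell}-1=O(\ell)$, the error has total variation $O(1/\Lambda)$.

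The element $x_1$ commutes with $u_2$ and $Z-x_1$. So it commutes with $c(u_2,Z-x_1)$ and with the $u_2$-degree zero part of $Z-x_1$, which is $\bar Z-\bar x_1$. The latter element also commutes with $u_1$, hence with $c(u_1,x_1)$ and $\bar x_1$.

Likewise $t$ commutes with $c(u_1+u_2,Z-t)$ and with $\bar Z-\bar t$, and $\bar Z-\bar t$ commutes with $c(u_2,t)$ and $\bar t$. The same argument gives $[\bar Z,\bar s]=0$.

Multiplying out, route 1 therefore gives $\langle2\bar Z-\bar t\rangle\,Q\,\langle Z+x_1\rangle$, where $Q$ is the left side of (3). Route 2 gives the same expression with $Q$ the right side. Both sides are independent of $\Lambda$, so they are equal. ∎

## 4. The coideal as a conjugate of $U(\mathfrak k)$

Define
$$\mathcal J=c(1\otimes u,\Omega),\qquad\mathcal C=c(1\otimes u,\ 2\Omega^{\mathfrak k}+1\otimes C^{\mathfrak k}),\qquad\mathbf c=c(u,C^{\mathfrak k}).$$
By construction $\mathcal C\in(U(\mathfrak k)\otimes U(\mathfrak g))[[\hbar]]$ and $(\varepsilon\otimes\mathrm{id})\mathcal C=\mathbf c$. This is the analytic counterpart of the support property of $\mathbb K$. All three elements are invariant under $M$ and $\Gamma$, and $\mathcal J$ is also invariant under $L$ and $\tau$.

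Fix a Drinfeld pair $(\pi_X,\mathcal E_X)$ for $\mathfrak g_X$ that is invariant under diagram automorphisms, as in (Q4). Put
$$\mathcal F=\mathcal E_X\,2^{-\hbar(\Omega^{\mathfrak m}-\Omega^{\mathfrak a})}\mathcal J,\qquad\mathcal G=\mathcal E_X\,\mathcal C,\qquad\Delta_{\mathcal F}=\operatorname{Ad}\mathcal F\circ\Delta_0 .$$

**Lemma 4.1.** *The element $\mathcal F$ satisfies (1). Both $\mathbf c\,U(\mathfrak k)[[\hbar]]\,\mathbf c^{-1}$ and $U(\mathfrak m)[[\hbar]]$ are right coideals for $\Delta_{\mathcal F}$.*

*Proof.* Let $\Phi_X$ be the KZ associator of $\mathfrak g_X$. Apply Lemma 3.3 to $(\Omega_{01},\Omega_{02},\Omega_{12},0)$. Since $\bar\Omega=\Omega^{\mathfrak l}$, we get
$$\Phi_X\,\mathcal J_{0,1}\mathcal J_{01,2}=\mathcal J_{1,2}\mathcal J_{0,12}\Phi .$$
As $\mathcal J$ is $\mathfrak l$-invariant, it follows that $\mathcal E_X\mathcal J$ satisfies (1). So does $\mathcal F$, which is its gauge transform by the central element $2^{\hbar(C^{\mathfrak m}-C^{\mathfrak a})/2}$ of $U(\mathfrak l)[[\hbar]]$.

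Next apply Lemma 3.3 to
$$x_j=2\Omega^{\mathfrak k}_{0j}+C^{\mathfrak k}_j,\qquad t=\Omega_{12},\qquad s=\Omega^{\mathfrak k}_{12}-\Omega^{\mathfrak p}_{12}.$$
Here $Z$ is the iterated coproduct of $C^{\mathfrak k}$ minus $C^{\mathfrak k}_0$, so the hypotheses hold. We have
$$c(u_1,x_1)=\mathcal C_{0,1},\qquad c(u_2,Z-x_1)=\mathcal C_{01,2},\qquad c(u_1+u_2,Z-t)=c(u_1+u_2,Z)=\mathcal C_{0,12}.$$
The barred elements are
$$\bar x_1=2\Omega^{\mathfrak m}_{01}+\overline{C^{\mathfrak k}_1},\qquad\bar t=\Omega^{\mathfrak m}_{12}+\Omega^{\mathfrak a}_{12},\qquad\bar s=\Omega^{\mathfrak m}_{12}-\Omega^{\mathfrak a}_{12}.$$
The terms $\overline{C^{\mathfrak k}_1}$ and $\Omega^{\mathfrak a}_{12}$ commute with all the others. Using $w^2$ as the variable therefore gives $\Psi(\bar x_1,\bar t,\bar s)=2^{\hbar\bar s}\Phi_X$.

Multiply (3) on the left by $(\mathcal E_X)_{1,2}(\mathcal E_X)_{0,12}2^{-\hbar\bar s}$ and use $\mathfrak m$-invariance. This yields
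$$\mathcal G_{0,1}\mathcal G_{01,2}=\mathcal F_{1,2}\,\mathcal G_{0,12}\,\Psi(x_1,t,s).$$
Applying the counit to leg $0$ gives $(\mathbf c\otimes1)\mathcal G=\mathcal F\Delta_0(\mathbf c)\Psi'$, where $\Psi'$ commutes with $\Delta_0(\mathfrak k)$. Hence, for $x\in U(\mathfrak k)$,
$$\Delta_{\mathcal F}(\mathbf cx\mathbf c^{-1})=(\mathbf c\otimes1)\,\mathcal G\Delta_0(x)\mathcal G^{-1}(\mathbf c^{-1}\otimes1).$$
Since $\mathcal G$ has its first leg in $U(\mathfrak k)$, the first subalgebra is a coideal. On $U(\mathfrak m)$ we simply have $\Delta_{\mathcal F}=\operatorname{Ad}\mathcal E_X\circ\Delta_0$. ∎

The next argument follows the cohomological method of [Dr] and [DS].

**Lemma 4.2.** *There is a $\tau$-equivariant $\pi$ such that $(\pi,\mathcal F)$ is a Drinfeld pair.*

*Proof.* Start with a $\tau$-invariant Drinfeld pair $(\pi,\mathcal E)$. Both $\mathcal E$ and $\mathcal F$ are invariant under $\mathfrak h$ and $\tau$. They share two further properties.

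First, take root vectors with $(e_\beta,e_{-\beta})=1$. The formula for $R$ in (Q4) gives
$$\mathcal E_{21}-\mathcal E\equiv\pi\mathrm i\hbar\sum_{\beta>0}(e_{-\beta}\otimes e_\beta-e_\beta\otimes e_{-\beta})\pmod{\hbar^2}.$$
The same holds for $\mathcal F$. The roots of $\mathfrak g_X$ come from $\mathcal E_X$, and the others come from $\mathcal J$ by (2).

Second, $\mathcal E$ acts on a product $v_\lambda\otimes v_\mu$ of highest vectors by a scalar symmetric in $\lambda,\mu$. This is because $R$ and $q^\Omega$ both act on it by $q^{(\lambda,\mu)}$. The same holds for $\mathcal F$, since $\mathcal J$ fixes this vector and the other two factors give symmetric scalars.

Suppose $\mathcal F\equiv\mathcal E\pmod{\hbar^n}$. By (1), their difference in order $n$ is a co-Hochschild cocycle of $U(\mathfrak g)$. It is therefore a coboundary plus some $f\in\Lambda^2\mathfrak g$. After a gauge transformation invariant under $\mathfrak h$ and $\tau$, we have
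$$\mathcal F\mathcal E^{-1}\equiv1+\hbar^nf\pmod{\hbar^{n+1}},\qquad f=f_0+\sum_{\beta>0}f_\beta\,e_\beta\wedge e_{-\beta},\quad f_0\in\Lambda^2\mathfrak h.$$
If $n=1$, the first property gives $f=0$.

Let $n\ge2$. The element $\mathcal F\mathcal E^{-1}$ satisfies the twist cocycle equation for $\operatorname{Ad}\mathcal E\circ\Delta_0$. Antisymmetrizing this equation in order $n+1<2n$ gives $\delta f=0$. Here $\delta$ is the standard cobracket, extended to a derivation of $\Lambda\mathfrak g$.

We have $\delta(\mathfrak h)=0$. Up to a common nonzero scalar, the part of $\delta(e_{\pm\beta})$ involving $\mathfrak h$ is $e_{\pm\beta}\wedge[e_\beta,e_{-\beta}]$. So the component of $\delta f$ in $\mathfrak h\wedge e_\beta\wedge e_{-\beta}$ vanishes only if $f_\beta=0$. The second property then gives $f_0=0$.

Thus the two twists agree modulo $\hbar^{n+1}$. The successive gauge transformations converge, and their limit carries $\mathcal E$ to $\mathcal F$. ∎

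Uniqueness results for coideal quantizations go back to [Le]. We need the following formal version.

**Lemma 4.3.** *Let $\mathfrak s$ be $\mathfrak k$ or $\mathfrak m$. Let $\mathbf D,\mathbf D'$ be quantizations of $\mathfrak s$ that agree modulo $\hbar^n$, where $n\ge1$. For $x\in\mathfrak s$ choose lifts $b\in\mathbf D$ and $b+\hbar^nb'\in\mathbf D'$. Let $\partial x$ be the class of $b'$ in $U(\mathfrak g)/U(\mathfrak s)$.*

*Then $\partial$ is a well-defined 1-cocycle $\mathfrak s\to\mathfrak g/\mathfrak s$. If it vanishes, $\mathbf D$ and $\mathbf D'$ agree modulo $\hbar^{n+1}$.*

*Proof.* Both subalgebras are closed under division by $\hbar$ in $\mathbf U$. So the recipe is independent of choices, and it defines a derivation $U(\mathfrak s)\to U(\mathfrak g)/U(\mathfrak s)$. This gives the cocycle identity and the last assertion.

Choose a $\mathbb C[[\hbar]]$-linear isomorphism $\iota=\mathrm{id}+\hbar^nD:\mathbf D\to\mathbf D'$ with $D(1)=0$. By the coideal properties,
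$$\hbar^n\bigl(\Delta(Db)-(D\otimes\mathrm{id})\Delta b\bigr)=\Delta(\iota b)-(\iota\otimes\mathrm{id})\Delta b\in\mathbf D'\,\widehat\otimes\,\mathbf U .$$
Let $b$ lift $x\in\mathfrak s$, and let $x'$ be the classical limit of $Db$. Dividing by $\hbar^n$ and reducing gives $\Delta_0x'-x'\otimes1\in U(\mathfrak s)\otimes U(\mathfrak g)$. By Lemma 2.2(a), $\partial x\in\mathfrak g/\mathfrak s$. ∎

**Proposition 4.4.** *There is an algebra isomorphism $\pi:\mathbf U\to U(\mathfrak g)[[\hbar]]$, equal to the identity on $\mathfrak h$ and modulo $\hbar$, such that*
$$\pi(\mathbf B)=\mathbf c\,U(\mathfrak k)[[\hbar]]\,\mathbf c^{-1},\qquad\pi|_{\mathbf U_X}=\pi_X .$$

*Proof.* Take $\pi$ from Lemma 4.2. It is equivariant under $\exp\mathfrak h$ and $\Gamma$.

First compare the quantizations $\mathbf U_{\mathfrak m}$ and $\pi^{-1}(U(\mathfrak m)[[\hbar]])$ of $\mathfrak m$. Both contain $\mathfrak t$ and are stable under $\exp\mathfrak h$. So in each order $\partial$ kills $\mathfrak t$ and preserves weights. No root of $\mathfrak m$ is a weight of $\mathfrak g/\mathfrak m$, so $\partial=0$. The two quantizations are therefore equal.

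Now compare $\mathbf B$ with $\mathbf B'=\pi^{-1}(\mathbf c\,U(\mathfrak k)[[\hbar]]\,\mathbf c^{-1})$. Both are $\Gamma$-stable quantizations of $\mathfrak k$ that contain $\mathbf U_{\mathfrak m}$. Suppose they agree modulo $\hbar^n$.

The Lie algebra $\mathfrak k$ is reductive, and $\mathfrak p$ is a semisimple $\mathfrak k$-module without invariants. Hence $H^1(\mathfrak k,\mathfrak p)=0$, and $\partial=[p,\cdot\,]$ for a unique $p\in\mathfrak p$. This $p$ is invariant under $\mathfrak m$ and $\Gamma$, so $p\in\mathfrak a$ by Lemma 2.3.

It follows that $\operatorname{Ad}(e^{\hbar^np})\mathbf B$ is again a $\Gamma$-stable quantization containing $\mathbf U_{\mathfrak m}$, and it agrees with $\mathbf B'$ modulo $\hbar^{n+1}$. In the limit, $\mathbf B'=\operatorname{Ad}(e^\xi)\mathbf B$ with $\xi\in\hbar\mathfrak a[[\hbar]]$. Replace $\pi$ by $\pi\circ\operatorname{Ad}(e^\xi)$.

Finally, Whitehead's lemma gives $\pi|_{\mathbf U_X}=\operatorname{Ad}g\circ\pi_X$ with $g\in1+\hbar U(\mathfrak m)[[\hbar]]$. This $g$ commutes with $\mathfrak h\cap\mathfrak g_X$, with the centre of $\mathfrak l$, and with $\mathbf c$. Replace $\pi$ by $\operatorname{Ad}g^{-1}\circ\pi$. ∎

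Put $\varphi_0=\operatorname{Ad}(\mathbf c^{-1})\circ\pi$ and extend it to completions. It identifies $\mathbf B$-linear maps between finite modules with series of $K$-linear maps. We draw three consequences.

1. By the double commutant theorem, $\varphi_0(\widehat{\mathbf B})=\mathcal U(K)[[\hbar]]$.
2. Let $\widehat{\mathbf B}^{(2)}$ be the algebra of natural operators on products of two finite modules that commute with $f\otimes1$ for all $\mathbf B$-linear $f$. It corresponds to $\mathcal U(K\times G)[[\hbar]]$. It contains $\mathbb K$ by (Q3), and it contains $\Delta(\widehat{\mathbf B})$ because $f\otimes1$ is $\mathbf B$-linear.
3. The integrable $\mathbf B$-modules are exactly the pullbacks of $V[[\hbar]]$ for finite-dimensional $K$-modules $V$. Indeed, each such $V$ is a summand of a $G$-module $W$, and every idempotent in $\operatorname{End}_K(W)[[\hbar]]$ is conjugate to its constant term.

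## 5. Proof of Theorem A

It suffices to find $\xi_i\in\mathbb C[[\hbar]]$ with $e^{\xi_i\check\alpha_i}S_{r_i}\Upsilon_i\in\widehat{\mathbf B}$. We then take $a=e^\xi$, where $\alpha_i(\xi)=\xi_i$ for all $i$.

The coideal of the subdiagram $J_i$ is contained in $\mathbf B$. So we may assume $I=J_i$. Write $r=r_i$ and $\Upsilon=\Upsilon_i$.

**Step 1: an operator normalizing $\widehat{\mathbf B}$.** This step is a form of the construction in [BaK].

The diagram involution $\nu=\tau\tau_0$ preserves $X$ and commutes with $\tau$. It also preserves $(y_j)$. Indeed, if $y_i\ne y_{\tau i}$, then the component of $i$ has type AIV, where $\tau=\tau_0$. So $\nu$ commutes with $\phi$ and preserves $\mathbf B$.

Put $g=\kappa_\theta S_X\kappa S_Iy^{-1}$. By (Q2), $\operatorname{Ad}g=\phi\nu$. By (Q3), for $b\in\mathbf B$,
$$\operatorname{Ad}(g\Upsilon)(b)=\phi\nu\phi^{-1}(b)=\nu(b).$$
Thus $g\Upsilon$ normalizes $\mathbf B$, and hence $\widehat{\mathbf B}$.

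Collecting the Cartan factors gives $g=q^{C^{\mathfrak t}}S_X^2\,e^{\xi'}S_r$ for some $\xi'\in\mathfrak h[[\hbar]]$. The elements $q^{C^{\mathfrak t}}$ and $S_X$, and those of $\exp(\mathfrak t[[\hbar]])$, are units of $\widehat{\mathbf B}$. So $a'S_r\Upsilon$ normalizes $\widehat{\mathbf B}$ for some $a'\in\exp(\mathfrak a[[\hbar]])$.

Its classical limit lies in $G$, normalizes $\mathfrak k$, and acts on $\mathfrak a$ as $r$. Since $L=AM$, this limit equals $a_0\dot r$ with $a_0\in A$ and $\dot r\in K$. Then $a_0$ normalizes $\mathfrak k$, so $a_0^{2\alpha_i}=1$ and $\operatorname{Ad}(a_0)\in\Gamma$. Therefore
$$\mathbf T=a_0^{-1}a'S_r\Upsilon$$
normalizes $\widehat{\mathbf B}$ and has classical limit $\dot r\in K$.

**Step 2: the coproduct of $\mathbf T$.** From (Q2) and (Q3),
$$\Delta(S_r)=(S_r\otimes S_r)\Theta_X^{-1}\Theta=(S_r\otimes S_r)\,q^{-\Omega^{\mathfrak a}}R_X^{-1}R,$$
$$R\,\Delta(\Upsilon)=\Delta^{\rm op}(\Upsilon)R=q^{\Omega^{\mathfrak a}}(R_X)_{21}^{-1}(\Upsilon\otimes1)\,\mathbb K .$$
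Both $\mathfrak a$ and $\Upsilon$ commute with $\mathbf U_{\mathfrak m}$. Hence
$$\Delta(S_r\Upsilon)=(S_r\Upsilon\otimes S_r)\,R_X^{-1}(R_X)_{21}^{-1}\,\mathbb K .$$
By the support property of $\mathbb K$, we conclude that $\Delta(\mathbf T)=(\mathbf T\otimes1)\,\mathbb X$ with $\mathbb X\in\widehat{\mathbf B}^{(2)}$.

**Step 3: $\mathbf T\in\widehat{\mathbf B}$.** Suppose $\mathbf T=b(1+\hbar^nx)$ with $b$ a unit of $\widehat{\mathbf B}$. This holds for $n=1$, since $\dot r\in K$. Put $\mathbb X'=\Delta(b)^{-1}(b\otimes1)\in\widehat{\mathbf B}^{(2)}$. Step 2 gives
$$\hbar^n\bigl(\Delta x-\mathbb X'(x\otimes1)\mathbb X\bigr)=\mathbb X'\mathbb X-1\in\widehat{\mathbf B}^{(2)}.$$
Modulo $\hbar$ we have $\mathbb X\equiv1\otimes\dot r$ and $\mathbb X'\equiv1\otimes\dot r^{-1}$. So the classical limit $x_0$ of $x$ satisfies $\Delta_0x_0-x_0\otimes1\in\mathcal U(K\times G)$. By Lemma 2.2(a), $x_0\in p+\mathcal U(K)$ for some $p\in\mathfrak p$.

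Since $1+\hbar^nx$ normalizes $\widehat{\mathbf B}$, we get $[p,\mathfrak k]\subset\mathfrak p\cap\mathcal U(K)=0$. Hence $p=0$, and we can pass from $n$ to $n+1$. As $\widehat{\mathbf B}$ is closed, $\mathbf T\in\widehat{\mathbf B}$. ∎

## 6. Proof of Theorems B and C

### 6.1 The monodromy is triangular

**Proposition 6.1.** *We have $\mathbf c\,\mathcal M_i\,\mathbf c^{-1}=\mathcal N_iY_i$, where $Y_i-1$ has only positive degrees.*

*Proof.* On $\mathfrak a_{\rm reg}$, with coordinate $v$, consider
$$\eta=\sum_{\alpha\in\Sigma^+}e^{-\mathrm i\operatorname{ad}v}(C_\alpha)\,d\log\alpha .$$
By Lemma 2.1, each summand depends only on $\alpha(v)$, and $\eta\wedge\eta=0$. So $\eta$ is flat.

Put $D=\sum C_\alpha=C^{\mathfrak k}-C^{\mathfrak m}$ and $\bar D=\sum\bar C_\alpha$. On the ray $v=zu$, the form $\eta$ is that of Lemma 3.2 for $(u,D)$, and $c(u,D)=\mathbf c$. On the ray $v=zr_iu$ we get instead $c(r_iu,D)=\dot r_i^{-1}\mathbf c\,\dot r_i$. The transport along $\Lambda^{-1}\gamma_i$ is $\approx P_i$.

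Now consider $\Lambda^2\gamma_i$, with coordinate $z=\alpha_i(v)$. Deform its detour to the unit semicircle, so that all exponentials in $\eta$ stay bounded. Roots not proportional to $\alpha_i$ have size comparable to $\Lambda^2$ along this path. Cut the path at $z=\pm\Lambda$.

On the two outer pieces we discard the oscillating terms. What remains is the form of $\bar\nabla^\hbar$.

On the middle piece, the roots not proportional to $\alpha_i$ contribute total variation $O(1/\Lambda)$, both to $\eta$ and to $\bar\nabla^\hbar$. What remains of $\eta$ is the form of Lemma 3.2 for $u/\alpha_i(u)$ and $x=C_{\alpha_i}+C_{2\alpha_i}$, where $C_{2\alpha_i}=0$ if $2\alpha_i\notin\Sigma$. Its transport is $\approx e^{\pi\mathrm i\hbar\bar x}Y(\Lambda)$, while that of $\bar\nabla^\hbar$ is $\approx e^{\pi\mathrm i\hbar\bar x}$.

Transports of $\bar\nabla^\hbar$ have degree zero. Hence the transport of $\eta$ along $\Lambda^2\gamma_i$ is $\approx\bar P_iY'(\Lambda)$, where $Y'(\Lambda)$ is tame and $Y'(\Lambda)-1$ has only positive degrees. Flatness now gives
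$$\langle2\bar D\rangle\,\dot r_i^{-1}\mathbf c\,\dot r_i\,\langle D\rangle\,P_i\approx\bar P_i\,Y'(\Lambda)\,\langle2\bar D\rangle\,\mathbf c\,\langle D\rangle .$$
Here $D$ commutes with $P_i$, and $\bar D$ commutes with $\bar P_i$. Therefore
$$\mathcal N_i^{-1}\mathbf c\,\mathcal M_i\,\mathbf c^{-1}\approx\langle-2\bar D\rangle\,Y'(\Lambda)\,\langle2\bar D\rangle .$$
The left side is independent of $\Lambda$. So it equals $1$ plus terms of positive degree. ∎

### 6.2 Comparison with the quantum operators

Put $\mathcal L_i=\pi(aS_{r_i}a^{-1})$ and $\zeta_i=\mathcal L_i^{-1}\mathcal N_i$. Then $\zeta_i\equiv1\pmod\hbar$.

**Step 1: $\zeta_i$ commutes with $\mathfrak l$.** The element $\bar P_i$ commutes with $\mathfrak l$, so $\mathcal N_i$ acts on $\mathfrak l$ as $\dot r_i$ does.

The element $aS_{r_i}a^{-1}$ acts on $\mathfrak h$ by $r_i$ and on $\mathbf U_X$ by a diagram automorphism. Since $\pi_X$ is equivariant, $\mathcal L_i$ acts on $\mathfrak h$ and $\mathfrak g_X$ by the same formulas. Thus $\mathcal L_i$ also acts on $\mathfrak l$ as its classical limit $\dot r_i$ does.

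**Step 2: $\zeta_i\in\mathcal U(M)[[\hbar]]$ and $\mathcal M_i=\varphi_0(\mathbf T_i)\,\zeta_i$.** By Theorem A, the element $x=\varphi_0(\mathbf T_i)^{-1}\mathcal M_i$ lies in $\mathcal U(K)[[\hbar]]$. By Proposition 6.1,
$$\mathbf cx\mathbf c^{-1}=\pi(\Upsilon_i)^{-1}\zeta_iY_i=\zeta_i+(\text{terms of positive degree}).$$
By Lemma 2.2(b), the constant term of $x$ lies in $\mathcal U(M)$. It therefore commutes with $\mathbf c$ and has degree zero. Subtract it, divide by $\hbar$, and repeat. We obtain $x\in\mathcal U(M)[[\hbar]]$. Thus $x=\mathbf cx\mathbf c^{-1}$ has degree zero, and $x=\zeta_i$.

Let $\mathcal Z$ be the group of elements of $1+\hbar\,\mathcal U(M)[[\hbar]]$ that commute with $\mathfrak l$. Since $L$ is connected, these elements are central in $\mathcal U(L)[[\hbar]]$. So $\mathcal Z$ is abelian and uniquely divisible, and $N_K(\mathfrak a)$ acts on it through $W_\Sigma$.

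The group $\mathcal Z$ contains the $\zeta_i$. It commutes with $\mathbf c$, $P_i$ and $\bar P_i$, which are $M$-invariant. Hence conjugation by each of $\mathcal M_i,\mathcal N_i,\mathcal L_i$ acts on $\mathcal Z$ as $r_i$.

**Step 3: $r_i(\zeta_i)\zeta_i=1$.** We have $\mathcal N_i^2=\mathcal L_i^2\,r_i(\zeta_i)\zeta_i$. We compare determinants on the $\mathfrak l$-isotypic component $V_\chi$, of highest weight $\chi$, in a finite-dimensional $G$-module $V$. Put $\mathfrak l_i=\mathfrak h+\mathfrak g_{J_i}$.

The operator $\mathcal N_i^2$ is $\dot r_i^2$ times the transport of $\bar\nabla^\hbar$ along a loop. This loop winds once around $\ker\alpha_i$ and zero times around the other walls. Since $\bar C_{\alpha_i}+\bar C_{2\alpha_i}=\frac12(C^{\mathfrak l_i}-C^{\mathfrak l})$, the determinant of $\mathcal N_i^2$ on $V_\chi$ is a constant multiple of
$$q^{\operatorname{tr}_{V_\chi}(C^{\mathfrak l_i}-C^{\mathfrak l})}.\tag{4}$$

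On the other hand, $\mathcal L_i^2=\pi(S_X^{-2}S_{J_i}^2)$. By (Q2), its eigenvalues on $V_\chi[[\hbar]]$ are
$$\pm q^{(\lambda,\lambda+2\rho_{J_i})-(\chi,\chi+2\rho_X)},$$
where $\lambda$ runs over the highest weights of the Levi constituents. Quantum and classical Levi branching multiplicities agree. So the determinant of $\mathcal L_i^2$ is also a constant multiple of (4).

Now $r_i(\zeta_i)\zeta_i$ acts on $V_\chi$ by a scalar in $1+\hbar\mathbb C[[\hbar]]$, and a positive power of this scalar is constant. So the scalar is $1$. This holds for all $V$ and $\chi$, which proves the claim.

**Step 4: removing the $\zeta_i$.** Both the $\mathcal N_i$ and the $\mathcal L_i=\mathcal N_i\zeta_i^{-1}$ satisfy the braid relations. Hence so do the elements $r_i\zeta_i^{-1}$ of $W_\Sigma\ltimes\mathcal Z$. By Step 3 these are involutions, so they define a splitting of $W_\Sigma\ltimes\mathcal Z\to W_\Sigma$.

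Since $W_\Sigma$ is finite and $\mathcal Z$ is uniquely divisible, $H^1(W_\Sigma,\mathcal Z)=0$. So there is $\zeta\in\mathcal Z$ with $\zeta_i^{-1}=r_i(\zeta)\zeta^{-1}$ for all $i$. Consequently
$$\varphi_0(\mathbf T_i)=\mathcal M_i\zeta_i^{-1}=\zeta\mathcal M_i\zeta^{-1},\qquad\mathcal L_i=\zeta\mathcal N_i\zeta^{-1}.$$

Put $\varphi=\operatorname{Ad}(\zeta^{-1})\circ\varphi_0$. Since $\zeta\in\mathcal U(K)[[\hbar]]$, the consequences listed at the end of §4 give Theorem B for $\nabla^\hbar$.

The map $\operatorname{Ad}(\mathbf c)\circ\varphi=\operatorname{Ad}(\zeta^{-1})\circ\pi$ sends $aS_{r_i}a^{-1}$ to $\mathcal N_i$ and $\mathbf T_i$ to $\mathcal N_iY_i$. It therefore sends $\Upsilon_i$ to $Y_i$. This proves Theorem C.

**Step 5: the opposite sign.** The proof is valid for either square root $\mathrm i$ of $-1$, with the upper half-plane defined accordingly. Replace $(\mathrm i,\hbar)$ by $(-\mathrm i,-\hbar)$. This leaves $q$, $\mathbf B$ and $\mathbf T_i$ unchanged.

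So the $\mathbf T_i$ also correspond to the elements $\dot r_iP_i'$, where $P_i'$ is the transport of $\nabla^{-\hbar}$ along the path passing below $0$. Reflecting that path by $r_i$ and reversing it gives $\gamma_i$. Hence $(\dot r_iP_i')^{-1}$ is $\dot r_i^{-1}$ times the transport of $\nabla^{-\hbar}$ along $\gamma_i$. This is the last assertion of Theorem B. ∎

## References

[ATL] A. Appel, V. Toledano Laredo, *Monodromy of the Casimir connection of a symmetrisable Kac–Moody algebra*, Invent. Math. 236 (2024).

[AV] A. Appel, B. Vlaar, *Tensor K-matrices for quantum symmetric pairs*, arXiv preprint, February 2024.

[BaK] M. Balagović, S. Kolb, *Universal K-matrix for quantum symmetric pairs*, J. Reine Angew. Math. 747 (2019).

[Bo] P. Boalch, *G-bundles, isomonodromy, and quantum Weyl groups*, Int. Math. Res. Not. (2002).

[BK] E. Bodish, A. Kalmykov, *Orthogonal Howe duality and dynamical (split) symmetric pairs*, arXiv:2405.08126.

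[BM] E. Bodish, I. Motorin, *A Kohno–Drinfeld theorem for ιquantum Weyl groups*, arXiv:2608.06473.

[DNTY] K. De Commer, S. Neshveyev, L. Tuset, M. Yamashita, *Comparison of quantizations of symmetric spaces: cyclotomic Knizhnik–Zamolodchikov equations and Letzter–Kolb coideals*, arXiv:2009.06018.

[DS] J. Donin, S. Shnider, *Cohomological construction of quantized universal enveloping algebras*, Trans. Amer. Math. Soc. 349 (1997).

[Dr] V. Drinfeld, *On almost cocommutative Hopf algebras* and *Quasi-Hopf algebras*, Leningrad Math. J. 1 (1990).

[En] B. Enriquez, *Quasi-reflection algebras and cyclotomic associators*, arXiv:math/0408035.

[Ko1] S. Kolb, *Quantum symmetric Kac–Moody pairs*, Adv. Math. 267 (2014).

[Ko2] S. Kolb, *Braided module categories via quantum symmetric pairs*, Proc. Lond. Math. Soc. 121 (2020).

[Le] G. Letzter, *Symmetric pairs for quantized enveloping algebras*, J. Algebra 220 (1999).

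[Lu] G. Lusztig, *Introduction to Quantum Groups*, Birkhäuser, 1993.

[TL] V. Toledano Laredo, *Quasi-Coxeter quasitriangular quasibialgebras and the Casimir connection*, arXiv:1601.04076.

[TLX] V. Toledano Laredo, X. Xu, *Stokes phenomena, Poisson–Lie groups and quantum groups*, arXiv:2202.10298.

[WZ1] W. Wang, W. Zhang, *An intrinsic approach to relative braid group symmetries on ıquantum groups*, arXiv:2201.01803.

[WZ2] W. Wang, W. Zhang, *Relative braid group symmetries on modified iquantum groups and their modules*, arXiv:2508.12041.

[Xu] X. Xu, *Stokes phenomenon and reflection equations*, arXiv:2006.03393.
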